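\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\NN}{{\mathbb{N}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cG}{{\mathcal{G}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\id}{{\mathrm{id}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\OS}{OS}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[The overshear group in every dimension]{Characteristic varieties of holomorphic automorphisms -- structure of the overshear group in every dimension}
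\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We attach a characteristic variety to every holomorphic automorphism of a smooth affine variety. With this invariant we prove that the overshear group of $\CC^n$ is a non-trivial free amalgamated product for every $n\geq 2$, and that it is acylindrically hyperbolic, hence not simple. The decomposition extends to all smooth affine varieties of dimension at least two. We also give closed formulas for automorphisms of $\CC^n$, $n\geq 3$, which are not compositions of overshears.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper is about the relations between overshears in dimension three and higher. We always assume $n\geq 2$, and write $z=(z_1,z')\in\CC\times\CC^{n-1}$.

\begin{definition}
An \emph{overshear} of $\CC^n$ is a linear conjugate of a map
\[
O_{u,v}(z)=\bigl(u(z')z_1+v(z'),\,z'\bigr),
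\]
where $u$ and $v$ are entire and $u$ has no zeros. If $u=1$ it is a \emph{shear}. The overshears generate the \emph{overshear group} $\OS(\CC^n)$, which contains all affine automorphisms.
\end{definition}

Answering a question of Rosay and Rudin \cite{RR}, Anders\'en \cite{An} and Anders\'en and Lempert \cite{AL} proved that $\OS(\CC^n)$ is a dense but proper subgroup of the holomorphic automorphism group $\Aut(\CC^n)$. In dimension two its structure is known. Ahern and Rudin \cite{AR} showed that $\OS(\CC^2)$ is the amalgamated product of the affine and the triangular group. Andrist, Kutzschebauch and Lind \cite{AKL} proved the corresponding theorem for Danielewski surfaces $xy=p(z)$ with $\deg p\geq4$. Both proofs use Nevanlinna theory, and in both cases one can write down automorphisms outside the overshear group.

For $n\geq3$ the affine and the triangular group satisfy additional relations, and no structure theorem has been available. Nor has a concrete element of $\Aut(\CC^n)\setminus\OS(\CC^n)$ been known, since the proof in \cite{AL} is a Baire category argument. See \cite[Section 5]{AKL} and the survey \cite[Section 2]{Ku}. We settle both points.

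\begin{definition}
An entire function on $\CC^d$ is \emph{differentially algebraic} if it satisfies a non-trivial polynomial partial differential equation, that is, if its derivatives of all orders $\geq 0$ are algebraically dependent over the field of rational functions. Otherwise it is \emph{differentially transcendental}.
\end{definition}

Polynomials are differentially algebraic, and so is every function on $\CC^d$ which depends on fewer than $d$ variables.

\begin{theorem*}[\ref{StructureTheorem}]
Let $A$ be the group generated by the affine automorphisms and the $O_{u,v}$ with $u,v$ differentially algebraic. Let $J$ consist of the elements of $\OS(\CC^n)$ which permute the lines parallel to the $z_1$-axis. Then
\[
\OS(\CC^n)=A*_{A\cap J}J,\qquad A\neq A\cap J\neq J .
\]
\end{theorem*}

Theorem \ref{GeneralTheorem} gives such a decomposition for overshear groups of arbitrary smooth affine varieties. Our concrete examples are the following.

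\begin{theorem*}[\ref{ConcreteTheorem}]
Let $q=z_1z_2+z_3^2+\dots+z_n^2$ and let $\Gamma$ be Euler's Gamma function. The automorphism
\[
z\mapsto\bigl(z_1e^{1/\Gamma(q)},\,z_2e^{-1/\Gamma(q)},\,z_3,\dots,z_n\bigr)
\]
is not a composition of overshears and polynomial automorphisms. The same holds for the Nagata automorphism of $\CC^3$ with its invariant quadratic form $q$ replaced by $1/\Gamma(q)$.
\end{theorem*}

The structure theorem also gives information about normal subgroups.

\begin{theorem*}[\ref{NonSimple}]
The overshear group and the shear group of $\CC^n$ are acylindrically hyperbolic. In particular they are not simple, and every countable group embeds in a quotient of each of them.
\end{theorem*}

There are related algebraic results for the tame group of $\CC^3$, based on the work of Shestakov and Umirbaev \cite{SU}. Wright \cite{Wr} described that group as an amalgam of three subgroups, and Lamy and Przytycki \cite{LP} proved that it is acylindrically hyperbolic. Their methods depend on degrees of polynomials, and we do not use them.

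In place of growth we measure on how many arbitrary functions an automorphism depends, and in which directions. The starting point is Hilbert's observation, made in connection with his thirteenth problem and developed by Ostrowski \cite{Os}, that superpositions of analytic functions of fewer variables satisfy algebraic differential equations. We work with Kolchin's differential type \cite{Ko}, in the form given to it by Johnson \cite{Jo} through K\"ahler differentials. This leads to a cone $\Char F$ in the generic cotangent space, for every automorphism $F$. Hilbert's observation only bounds the dimension of this cone, whereas we use its position. The hyperplanes in $\Char F$ correspond to foliations by curves. We show that a reduced word in overshears has one such foliation for each differentially transcendental letter. These foliations behave under composition like the contracted hypersurfaces of a birational map, compare \cite{CC}.

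Section \ref{SecAlgebra} collects the differential algebra that we need. In Section \ref{SecChar} we define $\Char F$, and in Section \ref{SecOvershears} we compute it for overshears. The structure theorems are proved in Section \ref{SecStructure}. The examples and the non-simplicity follow in Section \ref{SecExamples}.

\section{Differential algebra for Algebraic Varieties}\label{SecAlgebra}

The material of this section is standard. Let $X$ be a smooth irreducible affine variety of dimension $n\geq2$. We use the following notation:
\begin{align*}
R&\quad\text{the field of rational functions on }X,\\
M&\quad\text{the field of meromorphic functions on }X,\\
V,\ \Omega&\quad\text{the $M$-vector spaces of meromorphic vector fields and $1$-forms},\\
D&\quad\text{the ring of differential operators with meromorphic coefficients}.
\end{align*}
A transcendence basis $t_1,\dots,t_n$ of $R$ gives a basis $dt_i$ of $\Omega$. The dual basis $\partial_i$ of $V$ consists of commuting rational vector fields, and $D=\bigoplus_\alpha M\partial^\alpha$. The graded ring of $D$ for the filtration by order is the polynomial ring $\Sym_MV$. We put $T^*=\Spec\Sym_MV$. This is an affine $n$-space over $M$ whose $M$-points are the meromorphic $1$-forms.

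By a \emph{foliation} we mean a one-dimensional $M$-subspace of $V$. A field $\theta\neq0$ spans the foliation $\cF_\theta$. It is also a linear function on $T^*$, whose zero set is an irreducible hyperplane $\cF_\theta^\perp$.

\begin{proposition}[{\cite[Appendix D]{HTT}}]\label{prop:char}
Every finitely generated left $D$-module $N$ has a \emph{characteristic variety} $\Char N$, a closed cone in $T^*$, with the following properties.
\begin{enumerate}
\item For a left ideal $I$, $\Char(D/I)$ is the common zero set of the principal symbols of the elements of $I$.
\item For a submodule $N'\subset N$ we have $\Char N=\Char N'\cup\Char(N/N')$.
\end{enumerate}
\end{proposition}

In particular $N\subset N_1+N_2$ implies $\Char N\subset\Char N_1\cup\Char N_2$.

Let $\delta:M\to\Omega_{M/\CC}$ be the universal derivation of the \emph{abstract} field extension $M/\CC$. There is an $M$-linear map $\pi:\Omega_{M/\CC}\to\Omega$ with $\pi(\delta f)=df$. We put
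\[
E=\ker\pi .
\]
A field $\xi\in V$ is a derivation of $M$. It therefore acts on $\Omega_{M/\CC}$ by the Lie derivative $L_\xi(a\,\delta b)=\xi(a)\,\delta b+a\,\delta(\xi b)$. This action is compatible with $\pi$, so it preserves $E$. One has
\[
L_\xi(ce)=\xi(c)e+cL_\xi e,\qquad [L_\xi,L_\eta]=L_{[\xi,\eta]},\qquad L_{c\xi}e=cL_\xi e+\pi(e)(\xi)\,\delta c .
\]
The last term vanishes for $e\in E$. Hence $E$ is a left $D$-module, with $\xi$ acting as $L_\xi$.

The objects $D$, $T^*$ and $E$ depend only on the complex manifold $X$. Every holomorphic automorphism $G\in\Aut(X)$ acts on them by pull-back, and $G^*(Pe)=G^*P\cdot G^*e$. Consequently $\Char(G^*N)=G^*\Char N$ for every finitely generated submodule $N\subset E$. The action on $T^*$ preserves dimensions, and $G^*(\cF^\perp)=(G^*\cF)^\perp$.

The algebraic structure enters through the $M$-linear section $s:\Omega\to\Omega_{M/\CC}$ of $\pi$ given by $s(dt_i)=\delta t_i$. Since $R$ is algebraic over $\CC(t_1,\dots,t_n)$, we have $s(dr)=\delta r$ for all $r\in R$. For $f\in M$ we define
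\[
\kappa(f)=\delta f-s(df)\in E .
\]

\begin{lemma}\label{lem:kappa}
The map $\kappa:M\to E$ is a derivation which vanishes on $R$. Moreover:
\begin{enumerate}
\item $\theta\,\kappa(f)=\kappa(\theta f)$ for every rational vector field $\theta$.
\item Functions $f_1,\dots,f_m\in M$ are algebraically independent over $R$ if and only if $\kappa(f_1),\dots,\kappa(f_m)$ are linearly independent over $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion is clear. If $\theta$ is rational then $\theta t_i\in R$, so
\[
L_\theta s(a\,dt_i)=\theta(a)\,\delta t_i+a\,\delta(\theta t_i)=s\bigl(L_\theta(a\,dt_i)\bigr).
\]
Thus $L_\theta$ commutes with $s$. It also commutes with $d$ and $\delta$, which gives (1).

We have $\Omega_{M/\CC}=s(\Omega)\oplus E$, and $s(\Omega)$ is the $M$-span of $\delta R$. So $E\cong\Omega_{M/R}$, and $\kappa$ corresponds to the universal derivation of $M/R$. Now (2) is the usual criterion in characteristic zero \cite[Theorem 16.14]{Ei}.
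\end{proof}

\section{Characteristic Varieties of Automorphisms}\label{SecChar}

\begin{definition}
For $F\in\Aut(X)$ let $E(F)\subset E$ be the $D$-module generated by the elements $\kappa(r\circ F)$, $r\in R$. It is finitely generated, because $\kappa$ is a derivation and $R$ is a finitely generated field. The \emph{characteristic variety} and the \emph{web} of $F$ are
\[
\Char F=\Char E(F),\qquad W(F)=\{\cF:\ \cF^\perp\subset\Char F\}.
\]
We put $\Aut^{\leq d}(X)=\{F\in\Aut(X):\dim\Char F\leq d\}$.
\end{definition}

An algebraic automorphism has $E(F)=0$ and $\Char F=\emptyset$. To bound $\Char F$ from below we use
\[
K(F)=\{f\in M:\ \kappa(f)\in E(F)\}.
\]
By Lemma \ref{lem:kappa} this is a field which contains $R$ and $F^*R$ and is stable under rational vector fields. For $f\in K(F)$ we have $\Char D\kappa(f)\subset\Char F$.

\begin{proposition}\label{prop:composition}
For all $F,G\in\Aut(X)$,
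\[
\Char(F\circ G)\subset G^*\Char F\cup\Char G,\qquad G^*\Char(G^{-1})=\Char G .
\]
In particular $\Aut^{\leq d}(X)$ is a group.
\end{proposition}
\begin{proof}
The map $s^G=G^*\circ s\circ(G^*)^{-1}$ is again an $M$-linear section of $\pi$. For $r\in R$ it satisfies
\[
(s^G-s)\bigl(d(r\circ G)\bigr)=\kappa(r\circ G).
\]
The forms $d(r\circ G)$ span $\Omega$. Hence $E(G)$ is the $D$-module generated by the image of $s^G-s$. From $(F\circ G)^*=G^*F^*$ we get
\[
s^{F\circ G}-s=G^*\circ(s^F-s)\circ(G^*)^{-1}+(s^G-s).
\]
It follows that $E(F\circ G)\subset G^*E(F)+E(G)$. For $F=G^{-1}$ the left hand side of the identity is zero, so $G^*E(G^{-1})=E(G)$. Now apply Proposition \ref{prop:char}.
\end{proof}

\begin{lemma}\label{lem:web}
We have $W(F\circ G)\subset G^*W(F)\cup W(G)$. Equality holds if the two sets on the right are disjoint.
\end{lemma}
\begin{proof}
The inclusion follows from Proposition \ref{prop:composition}, since hyperplanes are irreducible. We apply it to $G=F^{-1}\circ(F\circ G)$ and to $F=(F\circ G)\circ G^{-1}$. Together with the formula for inverses this gives
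\[
W(G)\subset G^*W(F)\cup W(F\circ G),\qquad G^*W(F)\subset W(F\circ G)\cup W(G),
\]
and the second assertion follows.
\end{proof}

\section{Characteristic Varieties of Overshears}\label{SecOvershears}

\begin{lemma}\label{lem:functions}
Let $h_1,\dots,h_d$ be algebraically independent regular functions on $X$, and let $\Lambda\subset T^*$ be the linear subspace spanned by $dh_1,\dots,dh_d$. Let $\varphi\in\cO(\CC^d)$. If $\varphi$ is differentially transcendental then $\Char D\kappa(\varphi\circ h)=\Lambda$. Otherwise this variety is a proper closed subset of $\Lambda$.
\end{lemma}
\begin{proof}
Extend $h$ to a transcendence basis $h_1,\dots,h_n$ of $R$, with dual fields $\partial_i$. Then $\Lambda$ is the zero set of $\partial_{d+1},\dots,\partial_n$. Put $e=\kappa(\varphi\circ h)$ and write $\varphi_\alpha$, $\alpha\in\NN^d$, for the derivatives of $\varphi$. By Lemma \ref{lem:kappa},
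\[
\partial^\alpha e=\kappa(\varphi_\alpha\circ h)\quad(\alpha\in\NN^d),\qquad\partial_je=0\quad(j>d).
\]
The functions $\varphi_\alpha\circ h$ are algebraically dependent over $R$ if and only if they are so over $\CC(h_1,\dots,h_n)$. The $h_i$ are local coordinates at a general point. Comparing coefficients of the monomials in $h_{d+1},\dots,h_n$, we see that this happens if and only if $\varphi$ is differentially algebraic.

If $\varphi$ is differentially transcendental, the $\partial^\alpha e$ with $\alpha\in\NN^d$ are therefore linearly independent over $M$. The annihilator of $e$ is then spanned over $M$ by the monomials in the $\partial_i$ which involve some $\partial_j$ with $j>d$. So $\Char De=\Lambda$. Otherwise $e$ is also killed by a non-zero operator in $\partial_1,\dots,\partial_d$ alone, and its principal symbol does not vanish identically on $\Lambda$.
\end{proof}

For $d=1$ the function $1/\Gamma$ is differentially transcendental by H\"older's theorem \cite{Ho}. In several variables a classical gap argument, compare \cite{Os}, gives an example.

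\begin{lemma}\label{lem:gap}
Let $\alpha_k=(k!,2^k,3^k,5^k,\dots)\in\NN^d$, where the bases are the first $d-1$ primes. The entire function $\varphi(z)=\sum_{k\geq1}z^{\alpha_k}/(k!)!$ is differentially transcendental.
\end{lemma}
\begin{proof}
Put $\vartheta_i=z_i\,\partial/\partial z_i$. For a polynomial $P$ in $z$ and in variables $y_\beta$, let $P[\varphi]$ be the result of substituting $y_\beta=\vartheta^\beta\varphi$. Suppose that $P[\varphi]=0$, with $P\neq0$ of minimal degree in the $y_\beta$. By minimality the series
\[
\sum_\beta\frac{\partial P}{\partial y_\beta}[\varphi]\;Y^\beta=\sum_\gamma z^\gamma Q_\gamma(Y),\qquad Q_\gamma\in\CC[Y_1,\dots,Y_d],
\]
is not zero. Let $\nu$ be the least $|\gamma|$ with $Q_\gamma\neq0$, and let $\varphi_{<k}$ be the sum of the first $k-1$ terms of $\varphi$. For large $k$, Taylor expansion of $P$ at $\varphi$ gives
\[
P[\varphi_{<k}]=-\frac{z^{\alpha_k}}{(k!)!}\sum_{|\gamma|=\nu}Q_\gamma(\alpha_k)z^\gamma+\bigl(\text{terms of degree}>|\alpha_k|+\nu\bigr).
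\]
The left hand side is a polynomial of degree $O((k-1)!)$, which is less than $|\alpha_k|$ for large $k$. So $Q_\gamma(\alpha_k)=0$ for $|\gamma|=\nu$ and all large $k$. But different monomials have different orders of growth along $\alpha_k$. Thus these $Q_\gamma$ vanish, a contradiction.
\end{proof}

\begin{corollary}\label{cor:overshear}
We have $\Char O_{u,v}\subset\cF_{\partial/\partial z_1}^\perp$. Moreover $O_{u,v}\in\Aut^{\leq n-2}(\CC^n)$ if and only if both $u$ and $v$ are differentially algebraic.
\end{corollary}
\begin{proof}
The field $K(O_{u,v})$ contains $uz_1+v$ and its $z_1$-derivative $u$, hence also $v$. Thus $E(O_{u,v})=D\kappa(u)+D\kappa(v)$. Apply Lemma \ref{lem:functions} with $h=z'$.
\end{proof}

The next theorem is what prevents cancellation in a reduced word.

\begin{theorem}\label{MainEstimate}
Let $\theta$ and $\theta'$ be non-zero complete algebraic vector fields on $X$. If $F\in\Aut(X)$ satisfies $F^*\cF_{\theta'}=\cF_\theta$, then $\Char F\subset\cF_\theta^\perp$.
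\end{theorem}
\begin{proof}
The holomorphic field $\eta=F^*\theta'$ is complete, and $\eta=a\theta$ for some $a\in M\setminus\{0\}$. We claim that
\begin{equation}\label{eq:ode}
\theta a\cdot\theta^3a=(\theta^2a)^2 .
\end{equation}
It suffices to check this at a point $p$ where neither $\theta$ nor $\eta$ vanishes. Outside their common zeros the two fields span a regular foliation by curves. Its leaf $L$ through $p$ is invariant under both flows. The Riemann surface $L$ is non-compact, because $X$ is affine, and it receives a non-constant holomorphic map from $\CC$. So $L$ is $\CC$ or $\CC^*$, and the complete holomorphic vector fields on $L$ form a Lie algebra of dimension at most two. Hence on $L$ we have
\[
\theta(a)\,\theta=[\theta,\eta]=\lambda\theta+\mu\eta
\]
with constants $\lambda,\mu$. Thus $\theta a=\lambda+\mu a$ on $L$ near $p$, which gives \eqref{eq:ode} at $p$.

For $r\in R$ we have $\theta(F^*r)=F^*(\theta'r)/a$. By this and \eqref{eq:ode}, the field $K$ generated by $F^*R$, $a$, $\theta a$ and $\theta^2a$ is stable under $\theta$. It is finitely generated over $\CC$, so $\kappa(K)$ spans a finite-dimensional $M$-vector space. For $f\in F^*R$ the elements $\theta^j\kappa(f)=\kappa(\theta^jf)$, $j\geq 0$, are therefore linearly dependent. So $\kappa(f)$ is killed by an operator whose principal symbol is a power of $\theta$. This shows $\Char D\kappa(f)\subset\cF_\theta^\perp$, and $E(F)$ is a finite sum of such modules.
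\end{proof}

Let $\Aut(X,\cF)$ denote the stabilizer of a foliation $\cF$. For a complete algebraic field $\theta\neq 0$ we conclude that
\begin{equation}\label{eq:letter}
W(F)=\{\cF_\theta\}\qquad\text{for all }F\in\Aut(X,\cF_\theta)\setminus\Aut^{\leq n-2}(X),
\end{equation}
while $W(F)=\emptyset$ for $F\in\Aut^{\leq n-2}(X)$.

\section{Application to the Overshear Group}\label{SecStructure}

\begin{theorem}\label{StructureTheorem}
Let $n\geq2$. Let $A$ be the group generated by the affine automorphisms of $\CC^n$ and the $O_{u,v}$ with $u,v$ differentially algebraic. Let $J$ be the stabilizer of $\cF_{\partial/\partial z_1}$ in $\OS(\CC^n)$. Then
\[
\OS(\CC^n)=A*_{A\cap J}J,\qquad A\neq A\cap J\neq J .
\]
Moreover $A=\OS(\CC^n)\cap\Aut^{\leq n-2}(\CC^n)$, and every element of $J$ has the form $c\circ O_{u,v}$ with $c\in A\cap J$.
\end{theorem}

In particular, if a polynomial automorphism is a composition of overshears, then it is a composition of overshears with differentially algebraic coefficients.

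For a general $X$, let $\Theta$ be a set of non-zero complete algebraic vector fields. If $\theta\in\Theta$ and $f\in\cO(X)$ satisfies $\theta^2f=0$, then $f\theta$ is complete \cite{Va}, and its flow preserves $\cF_\theta$. These flows generate the overshear group $\OS(X,\Theta)$. The constant fields on $\CC^n$ give $\OS(\CC^n)$. Another natural choice of $\Theta$ is the set of all locally nilpotent derivations, as in \cite{AK}.

\begin{theorem}\label{GeneralTheorem}
Let $X$ be a smooth irreducible affine variety of dimension $n\geq2$. Let $G=\OS(X,\Theta)$, or more generally let $G$ be generated by any subset of
\[
\Aut^{\leq n-2}(X)\cup\bigcup_{\theta\in\Theta}\Aut(X,\cF_\theta).
\]
Put $A=G\cap\Aut^{\leq n-2}(X)$. Among the $\cF_\theta$, $\theta\in\Theta$, choose representatives $\cF_i$, $i\in I$, modulo the action of $A$, and let $J_i=G\cap\Aut(X,\cF_i)$. Then $G$ is the free product of $A$ and the groups $J_i$, with each $J_i$ amalgamated to $A$ along $A\cap J_i$.

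If $\Theta$ contains two locally nilpotent derivations with different foliations, then $\OS(X,\Theta)$ is a non-trivial amalgamated product.
\end{theorem}

Both theorems follow from a computation of webs. Suppose that we are given foliations $\cF_i$, $i\in I$, of complete algebraic fields, a subgroup $A\subset\Aut^{\leq n-2}(X)$, and subgroups $J_i\subset\Aut(X,\cF_i)$. Assume that
\begin{enumerate}
\item[(a)] no element of $A$ carries $\cF_i$ to $\cF_j$ for $i\neq j$;
\item[(b)] $J_i\cap\Aut^{\leq n-2}(X)=A\cap\Aut(X,\cF_i)$ for all $i$.
\end{enumerate}
We denote the group in (b) by $C_i$. It equals $A\cap J_i$. A word
\begin{equation}\label{eq:word}
w=a_k\,j_k\,a_{k-1}\cdots a_1\,j_1\,a_0,\qquad a_l\in A,\quad j_l\in J_{i_l},\quad k\geq0,
\end{equation}
is \emph{reduced} if $j_l\notin C_{i_l}$ for all $l$, and $a_l\notin C_{i_l}$ whenever $0<l<k$ and $i_l=i_{l+1}$. By (a) and (b) the second condition says precisely that
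\begin{equation}\label{eq:reduced}
a_l^*\cF_{i_{l+1}}\neq\cF_{i_l}\qquad(0<l<k).
\end{equation}

\begin{lemma}\label{lem:words}
Let $w$ be a reduced word. Put $w_l=a_lj_l\cdots j_1a_0$ and $\cG_l=w_{l-1}^*\cF_{i_l}$. Then $\cG_1,\dots,\cG_k$ are pairwise different, and $W(w)=\{\cG_1,\dots,\cG_k\}$.
\end{lemma}
\begin{proof}
We use induction on $k$, the case $k=0$ being clear. We have $w=(a_kj_k)\circ w_{k-1}$. By \eqref{eq:letter} and Lemma \ref{lem:web}, $W(a_kj_k)=\{\cF_{i_k}\}$. By induction, $W(w_{k-1})=\{\cG_1,\dots,\cG_{k-1}\}$. In view of Lemma \ref{lem:web} it only remains to show that $\cG_k\neq\cG_l$ for $l<k$.

Suppose $\cG_k=\cG_l$. Write $w_{k-1}=m\circ j_l\circ w_{l-1}$, where $m=a_{k-1}j_{k-1}\cdots j_{l+1}a_l$ is a shorter reduced word. Since $j_l$ preserves $\cF_{i_l}$, we obtain
\[
m^*\cF_{i_k}=\cF_{i_l}.
\]
If $l=k-1$, then $m=a_l$, and this contradicts \eqref{eq:reduced}. If $l<k-1$, then $a_l^*\cF_{i_{l+1}}\in W(m)$ by induction. But $W(m)\subset\{\cF_{i_l}\}$ by Theorem \ref{MainEstimate}. This again contradicts \eqref{eq:reduced}.
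\end{proof}

\begin{proposition}\label{prop:amalgam}
Under the assumptions {\rm(a)} and {\rm(b)}, the group $G$ generated by $A$ and the $J_i$ is their free product with each $J_i$ amalgamated to $A$ along $C_i$. Moreover $G\cap\Aut^{\leq n-2}(X)=A$ and $G\cap\Aut(X,\cF_i)=J_i$.
\end{proposition}
\begin{proof}
Represent an element of the abstract amalgamated product by a word \eqref{eq:word} with minimal $k$. This word is reduced, so its web has exactly $k$ members. If $w\in\Aut^{\leq n-2}(X)$, and in particular if $w=\id$, then $k=0$. This proves the first two assertions.

If $w$ preserves $\cF_i$, then $W(w)\subset\{\cF_i\}$, so $k\leq1$. For $k=0$ we get $w\in C_i$. For $k=1$ we get $a_0^*\cF_{i_1}=\cF_i$. Hence $i_1=i$ and $a_0\in C_i$, and then also $a_1\in C_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{StructureTheorem}]
Let $\cF=\cF_{\partial/\partial z_1}$. The group $\Aut(\CC^n,\cF)$ consists of the maps
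\begin{equation}\label{eq:triangular}
z\mapsto\bigl(u(z')z_1+v(z'),\,\psi(z')\bigr),\qquad\psi\in\Aut(\CC^{n-1}).
\end{equation}
The maps $O_{u,v}$ form a normal subgroup $T$ of it. Put $C=A\cap\Aut(\CC^n,\cF)$ and $J_1=CT$. By Corollary \ref{cor:overshear} we have $A\subset\Aut^{\leq n-2}(\CC^n)$ and $T\cap\Aut^{\leq n-2}(\CC^n)\subset C$. So (b) holds, and (a) is void. The groups $A$ and $J_1$ generate $\OS(\CC^n)$. Proposition \ref{prop:amalgam} gives the decomposition, the description of $A$, and $J=J_1$. Finally $A\neq C$ because $A$ contains all linear automorphisms, and $J\neq C$ by Lemma \ref{lem:gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GeneralTheorem}]
Conditions (a) and (b) hold by construction. Every generator of $G$ lies in $A$ or in an $A$-conjugate of some $J_i$. So Proposition \ref{prop:amalgam} applies.

Now let $G=\OS(X,\Theta)$ and let $\theta\in\Theta$ be locally nilpotent. Its kernel contains algebraically independent regular functions $h_1,\dots,h_{n-1}$, and there is a regular function $r$ with $\theta r\neq0=\theta^2r$. Take $\varphi$ from Lemma \ref{lem:gap}, and let $F$ be the time-one map of $(\varphi\circ h)\theta$. Then $r\circ F=r+(\varphi\circ h)\,\theta r$, so $\varphi\circ h\in K(F)$. By Lemma \ref{lem:functions}, $F\notin A$. Hence $J_i\neq C_i$ for the class $i$ of $\cF_\theta$.

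Write $G=B*_{C_i}J_i$, where $B$ is generated by $A$ and the remaining $J_j$. If the second derivation lies in another class $j$, then $J_j\neq C_j$ in the same way. If it lies in the class $i$, then $A\neq C_i$. In both cases $B\neq C_i$.
\end{proof}

The Bass--Serre tree \cite{Se} of an amalgam $G=A*_CJ$ has the cosets $gA$ and $gJ$ as vertices and the cosets $gC$ as edges. Its first application concerns group actions. For surfaces compare \cite{AR,KK,KL}.

\begin{corollary}
Let a Lie group $H$ with finitely many components act continuously on $\CC^n$ by elements of $\OS(\CC^n)$. Then its image is conjugate in $\OS(\CC^n)$ to a subgroup of $A$ or of $J$. If $H$ is finite, it is conjugate to a subgroup of $A$.
\end{corollary}
\begin{proof}
The functions which satisfy a non-trivial equation of bounded order and degree form a closed set. Hence $A$ and the sets $(AT)^mA$ are Souslin subsets of the Polish group $\Aut(\CC^n)$. Their preimages cover $H$ and have the Baire property. By Pettis' theorem \cite[Theorem 9.9]{Ke}, one of these preimages contains a neighbourhood $U$ of the identity. So for some $\rho$ the elements of $U$ move the vertex $A$ by at most $2\rho$.

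Shrink $U$ so that it is symmetric and $U\cdot U$ lies in the image of the exponential map. Elements of $U\cdot U$ have roots of all orders, so they fix vertices. By \cite[I.6.5]{Se} any two elements of $U$ have a common fixed vertex. The fixed subtree of each element of $U$ also meets the ball of radius $\rho$ about the vertex $A$. By Helly's property for trees, any finitely many elements of $U$ have a common fixed vertex in this ball. Thus the identity component, and with it $H$, has a bounded orbit. So $H$ fixes a vertex.

It remains to treat a finite group $H\subset J$. Write $g\in H$ in the form \eqref{eq:triangular} with data $u_g,v_g,\psi_g$, so that $u_{hg}=(u_h\circ\psi_g)u_g$. Choose an entire function $b(z')$ with $b^{|H|}=\prod_hu_h$. Then $(b\circ\psi_g)u_g=\chi(g)b$ for a character $\chi$. The function
\[
\zeta=\frac1{|H|}\sum_{g\in H}\chi(g)^{-1}(bz_1)\circ g
\]
differs from $bz_1$ by a function of $z'$. Therefore $(\zeta,z')\in T$, and this map conjugates $g$ to $(\chi(g)z_1,\psi_g(z'))$. Since $J=CT$, the components of $\psi_g$ are components of an element of $C$. So the conjugate lies in $\OS(\CC^n)\cap\Aut^{\leq n-2}(\CC^n)=A$.
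\end{proof}

\section{Concrete Examples and Normal Subgroups}\label{SecExamples}

We begin with a necessary condition for membership in the overshear group.

\begin{proposition}\label{prop:criterion}
Let $q$ be a polynomial on $\CC^n$ which has an isolated critical point, and let $a\in\cO(\CC)$ be differentially transcendental. If $a\circ q\in K(F)$, then $F$ does not lie in the group generated by $\OS(\CC^n)$ and $\Aut^{\leq0}(\CC^n)$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:functions} we have $dq\in\Char F$. Suppose that $F$ lies in the group. The characteristic variety of an element of $\Aut^{\leq0}(\CC^n)$ is a cone of dimension at most zero, so it is contained in $\{0\}$. That of an overshear is contained in $\cF_\theta^\perp$ for a constant field $\theta\neq0$. By Proposition \ref{prop:composition},
\[
\Char F\subset\{0\}\cup\cF_{\eta_1}^\perp\cup\dots\cup\cF_{\eta_m}^\perp,
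\]
where each $\eta_l$ is the pull-back of a non-zero constant field by an automorphism. In particular the $\eta_l$ have no zeros. Now $\eta_l(q)=0$ for some $l$. The flow of $\eta_l$ preserves $q$, hence its critical set, and so it fixes the isolated critical point. This point is a zero of $\eta_l$, a contradiction.
\end{proof}

For $a\in\cO(\CC)$ and $q=xz+y^2$ we put
\[
N_a(x,y,z)=\bigl(x-2a(q)y-a(q)^2z,\ y+a(q)z,\ z\bigr).
\]
This map preserves $q$ and has inverse $N_{-a}$. For $a(t)=t$ it is the Nagata automorphism.

\begin{theorem}\label{ConcreteTheorem}
Let $a\in\cO(\CC)$ be differentially transcendental, for instance $a=1/\Gamma$. Let $q=z_1z_2+z_3^2+\dots+z_n^2$. Then
\[
F(z)=\bigl(z_1e^{a(q)},\,z_2e^{-a(q)},\,z_3,\dots,z_n\bigr)
\]
is an automorphism of $\CC^n$ which is not a composition of overshears and polynomial automorphisms. The same holds for the automorphism $N_a$ of $\CC^3$.
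\end{theorem}
\begin{proof}
The map $F$ preserves $q$, so we obtain its inverse by changing the sign of $a$. The field $K(F)$ contains $e^{a(q)}$. It also contains the logarithmic $z_1$-derivative $z_2a'(q)$, hence $a'(q)$. The function $a'$ is differentially transcendental, and $q$ has an isolated critical point at the origin. So Proposition \ref{prop:criterion} applies. It also applies to $N_a$, whose second component shows that $a(xz+y^2)\in K(N_a)$.
\end{proof}

With functions of $n-1$ variables we can exclude the overshears of all locally nilpotent derivations at once. The next result applies to $\CC^n$, to $\mathrm{SL}_m(\CC)$, and to the smooth hypersurfaces $xy=p(z_1,\dots,z_{n-1})$.

\begin{corollary}
Let $\CC^*$ act algebraically on $X$, with non-zero regular functions $x$ and $y$ of positive and of negative weight. Let $h_1,\dots,h_{n-1}$ be algebraically independent regular invariants, and let $\varphi$ be as in Lemma \ref{lem:gap}. Then the automorphism $F(p)=e^{\varphi(h(p))}\cdot p$ does not lie in the group generated by $\Aut^{\leq n-2}(X)$ and the overshears of all locally nilpotent derivations.
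\end{corollary}
\begin{proof}
Such invariants exist, because every homogeneous function has a power which becomes invariant after multiplication by a monomial in $x$ and $y$. Let $\theta$ generate the action and let $m$ be the weight of $x$. Then $K(F)$ contains $e^{m\varphi\circ h}$, and hence $(\partial\varphi/\partial z_1)\circ h$. So $\cF_\theta\in W(F)$ by Lemma \ref{lem:functions}.

Suppose that $F$ lies in the group. By Lemma \ref{lem:web} and \eqref{eq:letter}, $\cF_\theta$ is spanned by the pull-back $\eta$ of a locally nilpotent derivation under an automorphism. Choose a point $p$ where $x$, $y$ and $\eta$ do not vanish. The orbit $\CC^*\cdot p$ is a closed curve isomorphic to $\CC^*$. The integral curve of $\eta$ through $p$ is an injective map $\CC\to X$. It lies in the orbit for small times, hence for all times. But there is no injective holomorphic map $\CC\to\CC^*$.
\end{proof}

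We turn to normal subgroups. By a theorem of Minasyan and Osin \cite[Corollary 2.2]{MO}, an amalgam $G=A*_CJ$ with $A\neq C\neq J$ is virtually cyclic or acylindrically hyperbolic as soon as $C\cap g^{-1}Cg$ is finite for some $g\in G$. By Dahmani, Guirardel and Osin \cite{DGO}, every countable group embeds in a quotient of any given acylindrically hyperbolic group.

\begin{theorem}\label{NonSimple}
Let $G\subset\Aut(\CC^n)$ be a group which contains all shears and is generated by overshears and elements of $\Aut^{\leq n-2}(\CC^n)$. Then $G$ is acylindrically hyperbolic. Every countable group embeds in a quotient of $G$, and $G$ is not simple. In particular this holds for the overshear group and for the shear group.
\end{theorem}

By a \emph{symmetry} of $g\in\cO(\CC^{n-1})$ we mean a map $\lambda(y)=(a_jy_j+b_j)_j$, with all $a_j\neq0$, such that $g\circ\lambda=cg+c'$ for some constants $c,c'$.

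\begin{lemma}\label{lem:asymmetric}
There is a differentially transcendental $g\in\cO(\CC^{n-1})$ whose only symmetry is the identity.
\end{lemma}
\begin{proof}
The differentially algebraic functions form a countable union of closed sets. They avoid the dense set of functions $Q+\varepsilon\varphi$, where $Q$ is a polynomial, $\varepsilon\neq0$, and $\varphi$ is as in Lemma \ref{lem:gap}. So they form a meagre set.

The triples $(\lambda,c,c')$ with $\lambda\neq\id$ form a $\sigma$-compact space. Hence the functions with a non-trivial symmetry also form a countable union of closed sets. They avoid the dense set of polynomials
\[
Q+\varepsilon\sum_j\bigl(y_j^N+y_j^{N-2}+y_j^{N-3}\bigr),\qquad Q\neq 0,\quad N>\deg Q+3,\quad\varepsilon\neq0 .
\]
Indeed, for a symmetry of such a polynomial the terms of degree $N-1$ give $b_j=0$. The next two degrees give $a_j^{N-2}=a_j^{N-3}$, so $a_j=1$. The lemma now follows from Baire's theorem.
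\end{proof}

\begin{proof}[Proof of Theorem \ref{NonSimple}]
The group $G$ contains $\mathrm{SL}_n(\CC)$, which is transitive on the foliations of constant fields. By Theorem \ref{GeneralTheorem} we have $G=A*_CJ$, where now $A=G\cap\Aut^{\leq n-2}(\CC^n)$ and $J$ is the stabilizer of $\cF=\cF_{\partial/\partial z_1}$ in $G$. Take $g$ from Lemma \ref{lem:asymmetric}, put $\epsilon=(-1)^{n-1}$, and let
\[
\sigma(z)=(z',\epsilon z_1)\in A\setminus C,\qquad S=O_{1,\epsilon g}\in J\setminus C,\qquad P=\sigma\circ S .
\]
Then $P^k=(x_{k+1},\dots,x_{k+n})$, where $x_j=z_j$ for $j\leq n$ and
\begin{equation}\label{eq:recursion}
x_{k+n}=\epsilon x_k+g(x_{k+1},\dots,x_{k+n-1}).
\end{equation}
We will show that $C\cap P^{-(2n-1)}CP^{2n-1}$ is trivial. Since $G$ is uncountable, the results quoted above then give acylindrical hyperbolicity and the statement on quotients. Acylindrically hyperbolic groups are never simple \cite{DGO}.

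Let $\Phi$ lie in this intersection. The vertices $A,J,P^{-1}A,P^{-1}J,\dots$ form a path without backtracking in the Bass--Serre tree. The element $\Phi$ fixes its edges $C$ and $P^{-(2n-1)}C$, hence everything in between. So $\Phi$ preserves the foliations $\cG_k=(P^k)^*\cF$ for $0\leq k\leq2n-1$. The functions $x_{k+2},\dots,x_{k+n}$ are first integrals of $\cG_k$, and $x_{k+1}$ is not.

Fix $j$ with $n\leq j\leq2n+1$. Then $x_j$ is a common first integral of the $n-1$ foliations $\cG_{j-n},\dots,\cG_{j-2}$. These are linearly independent, because their pairing with $dx_{j-n+1},\dots,dx_{j-1}$ is triangular with non-zero diagonal. As $x_j\circ\Phi$ is also a common first integral, we get $d(x_j\circ\Phi)\wedge dx_j=0$. Since $x_j$ is a component of an automorphism, $x_j\circ\Phi$ is an entire function of $x_j$. The same applies to $\Phi^{-1}$, so
\[
x_j\circ\Phi=a_jx_j+b_j,\qquad a_j\neq0 .
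\]
Now compose \eqref{eq:recursion} with $\Phi$, for $k=n$ and for $k=n+1$. The functions $x_k,\dots,x_{k+n-1}$ are global coordinates. Setting $x_k=0$, we see that $\Phi$ acts on $(x_{k+1},\dots,x_{k+n-1})$ by a symmetry of $g$, that is, trivially. Thus $\Phi$ fixes $x_{n+1},\dots,x_{2n}$, and $\Phi=\id$.
\end{proof}

\begin{remark}
Theorem \ref{StructureTheorem} says nothing about the relations inside $A$, and for $n=2$ it does not replace the theorem of Ahern and Rudin. Our invariant is empty for polynomial automorphisms. So the question \cite[Section 2]{Ku} whether the Nagata automorphism itself lies in $\OS(\CC^3)$ remains open. The following example shows that in Theorem \ref{ConcreteTheorem} it is not enough for $a$ to be transcendental in the usual sense.
\end{remark}

\begin{example}
For a function $f$ of $xz$ and $y$ put $T_f(x,y,z)=(xe^{-f},y,ze^f)$. The maps $T_y$ and $T_{y^2}$ are products of two overshears. Let $B(x,y,z)=(x,y+xz,z)$. As in Smith's proof of stable tameness \cite{Sm},
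\[
T_{xz}=T_y^{-1}\circ B^{-1}\circ T_y\circ B\in\OS(\CC^3).
\]
So Anders\'en's two-dimensional example \cite{An} becomes a composition of overshears once a variable is added. For $q=xz+y^2$ it follows that $T_q=T_{xz}\circ T_{y^2}\in\OS(\CC^3)$. The map $N_1$ is linear, and a direct computation gives
\[
N_{\exp}=T_q^{-1}\circ N_1\circ T_q .
\]
Thus $N_{\exp}$ is a composition of overshears, while $N_{1/\Gamma}$ is not.
\end{example}

\end{document}
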